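# Kraichnan noise does not restore uniqueness for the 2D Euler equations with $L^p$ vorticity when $p$ is close to 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rough Kraichnan transport noise of regularity $\alpha\in(0,1)$ is known to restore uniqueness for the 2D Euler equations with $L^p$ vorticity when $p\ge 1/(1-\alpha)$. We give the first counterexamples below this threshold. For every $\alpha$ and $1<p\le 1+c\alpha^4$, every smooth, compactly supported, mean-zero vorticity on $\mathbb R^2$ generates infinitely many probabilistically strong, finite-energy solutions in $C_t(L^1\cap L^p)$. No external force is used. The proof combines convex integration with a localised, multiplicative version of the modified Da Prato–Debussche trick.

## 1. Introduction

On $\mathbb R^2$ consider
$$d\omega+u\cdot\nabla\omega\,dt+\sum_k\sigma_k\cdot\nabla\omega\circ dW^k=0,\qquad u=\mathcal K\omega:=\nabla^\perp\Delta^{-1}\omega .$$
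The $W^k$ are independent Brownian motions, and $x^\perp=(-x_2,x_1)$. We assume that, for some $\alpha\in(0,1]$ and $\kappa\ge0$,
$$\operatorname{div}\sigma_k=0,\qquad \sum_k\sigma_k(x)\otimes\sigma_k(x)=2\kappa I,\qquad \sum_k|\sigma_k(x)-\sigma_k(y)|^2\le C_\sigma|x-y|^{2\alpha}.\tag{H}$$
This includes the Kraichnan noise of regularity $\alpha\in(0,1)$, whose covariance has Fourier transform $\langle n\rangle^{-2-2\alpha}(I-n\otimes n/|n|^2)$.

As usual, the equation is read in Itô form. The nonlinearity is written in velocity form, which makes sense at finite energy:
$$\mathcal L\omega+\mathcal C(u\otimes u)\,dt=0,\tag{E}$$
where
$$\mathcal L\omega:=d\omega-\kappa\Delta\omega\,dt+\sum_k\operatorname{div}(\sigma_k\omega)\,dW^k,\qquad \mathcal C:=\operatorname{curl}\operatorname{div}.$$
A *solution* is an adapted process that satisfies (E) after testing with $C_c^\infty$ functions and integrating in time. Its paths are weakly continuous in $L^p$ and bounded in $L^1\cap L^p\cap\dot H^{-1}$. It is *probabilistically strong* if it is adapted to the augmented filtration of $W$.

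### Previous results

Coghi and Maurelli [CM] proved weak existence under Kraichnan noise for all $\dot H^{-1}$ data, in the class $L^\infty_t\dot H^{-1}\cap L^2_{\Omega,t}H^{-\alpha}$. They also proved pathwise uniqueness for $L^p$ vorticity with $p>3/2$ and suitable $\alpha$. Jiao and Luo [JL] extended uniqueness to $\alpha<\min(1-1/p,1/2)$. The best result is due to Bagnara and Galeati [BG]: for all $\alpha\in(0,1)$ and $p\ge1/(1-\alpha)$, pathwise uniqueness holds in
$$L^\infty_{\Omega,t}L^p\cap L^2_{\Omega,t}(\dot H^{-1}\cap\dot H^{-\alpha}).\tag{1}$$
Galeati, Luongo and Pappalettera [GLP, §1.1] expect uniqueness to fail in the supercritical range $p<1/(1-\alpha)$. They note that no counterexample in that range is available.

Non-uniqueness under transport noise is known for the 3D Euler and Navier–Stokes equations when the noise is *smooth* in space [HLP, P]. Those proofs remove the noise by composing with its stochastic flow. Rough Kraichnan noise has no flow of maps.

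Without noise, Bruè, Colombo and Kumar [BCK] proved non-uniqueness on $\mathbb T^2$ with vorticity in $C_tL^p$ for some $p>1$. Recent preprints such as [N] address larger $p$, also without noise.

### New results

**Theorem 1.** There is an absolute constant $c\in(0,1/3]$ with the following property. Assume (H), and let $1<p\le1+c\alpha^4$, $0<T<\infty$ and $2\le m<\infty$. Let $\omega_0\in C_c^\infty(\mathbb R^2)$ have mean zero; $\omega_0=0$ is allowed. Then (E) has infinitely many probabilistically strong solutions
$$\omega\in L^m\big(\Omega;C([0,T];L^1\cap L^p\cap\dot H^{-1})\big),\qquad\omega(0)=\omega_0,$$
with pairwise different laws.

Deterministic bounds on the vorticity do not restore uniqueness either.

**Theorem 2.** Under the same assumptions, there are infinitely many probabilistically weak solutions starting from $\omega_0$, with pairwise different laws, in
$$L^\infty_{\Omega,t}(L^1\cap L^p)\cap L^2(\Omega;L^\infty_t\dot H^{-1}).$$

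For $\alpha$ close to $1$ we may take $2/(1+\alpha)\le p\le1+c\alpha^4$. Then $L^1\cap L^p\subset\dot H^{-\alpha}$. For these parameters, **uniqueness in law fails in the class (1) itself, and in the Coghi–Maurelli existence class.**

Thus no Kraichnan noise restores uniqueness in $L^1\cap L^p$ for all $p>1$. We do not reach the conjectured threshold: the range $1+c\alpha^4<p<1/(1-\alpha)$ remains open.

### Method

Hofmanová, Luo, Zhu and Zhu [HLZZ] treat a rough additive noise by feeding it into a linear equation with an *artificial* dissipation. They then cancel that dissipation by convex integration. We apply this idea to multiplicative noise, afresh at each step. The noise acting on a new perturbation is absorbed by a field $\zeta$ with a very large artificial viscosity $A$. The price is a stress of size about $A\|\zeta\|_{L^1}$.

As in [BCK], the perturbation is a travelling Lamb–Chaplygin dipole, which cancels the old stress on time average. We also use temporal correctors, as in [CL], and an iteration in moments, as in [CDZ].

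Two further ingredients make $A\|\zeta\|_{L^1}$ small.

- The dipole makes only very short trips, during which it is carried by the noise frozen at its starting point. This cancels the Itô correction and gains a factor from (H).
- The starting points are ordered along a tree, as on a space-filling curve. At every parabolic scale the dipole then visits few cells, which keeps $\zeta$ concentrated.

## 2. Preliminaries

We write $\|\cdot\|_q$ for the $L^q(\mathbb R^2)$ norm and $[Z]_m=(\mathbb E|Z|^m)^{1/m}$. Sequences $g=(g_k)$ are measured pointwise in $\ell^2$. Implicit constants may depend on $\alpha,\kappa,C_\sigma,T$ and the order of the moments.

Put $v\mathring\otimes v=v\otimes v-\frac12|v|^2I$, so that $\mathcal C(v\mathring\otimes v)=\mathcal C(v\otimes v)$. The operator
$$\mathcal Sf=\nabla\mathcal Kf+(\nabla\mathcal Kf)^T$$
is a matrix of Calderón–Zygmund operators. Its values are symmetric and trace-free, and $\mathcal C\mathcal Sf=\Delta f$.

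We use the norms
$$\|f\|_{\mathcal W}=\sup_{\varrho\ge0}(1+\varrho)^{3/2}\|f\|_{L^2(|x|>\varrho)},$$
$$\|f\|_*=\sup_{t\le T}\|f(t)\|_{\mathcal W}+\sup_{t\le T,\ \delta\in2^{-\mathbb N_0},\ |y|\le\delta}\delta^{-1/16}\big\|f(t,\cdot+y)-f(\delta\lfloor t/\delta\rfloor)\big\|_{4/3}.$$
The second is a Hölder-type norm that allows jumps at dyadic times. Summing over dyadic annuli gives
$$\|f\|_{L^1(|x|>\varrho)}\lesssim(1+\varrho)^{-1/2}\|f\|_{\mathcal W},\qquad \|f\|_{L^{4/3}(|x|>\varrho)}\lesssim(1+\varrho)^{-1}\|f\|_{\mathcal W}.\tag{2}$$

**Lemma 3.** Let $f,g$ have zero spatial mean.

(a) For all $\varrho\ge0$,
$$\|\mathcal Sf\|_{\mathcal W}+(1+\varrho)\|\mathcal Kf\|_{L^4(|x|>\varrho)}+(1+\varrho)^{1/2}\|\mathcal Kf\|_{L^2(|x|>\varrho)}\lesssim\|f\|_{\mathcal W}.$$

(b) For $0<\theta<1$, $\ \|\mathcal Sf\|_1+\|\mathcal Kf\|_2\lesssim_\theta\|f\|_1^{1-\theta}\|f\|_{\mathcal W}^\theta$.

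(c) $\|\mathcal Sf\|_*\lesssim\|f\|_*$ and $\|\mathcal Kf\otimes\mathcal Kg\|_*\lesssim\|f\|_*\|g\|_*$.

*Proof.* In (a) and (b), normalise $\|f\|_{\mathcal W}=1$.

(a) The maps $\mathcal S:L^2\to L^2$ and $\mathcal K:L^{4/3}\to L^4$ are bounded. For $\varrho\ge1$, split $f=f_0+f_1$ with $f_0=f1_{|x|<\varrho/2}$. Then $\|\mathcal Sf_1\|_2\lesssim\varrho^{-3/2}$ and $\|\mathcal Kf_1\|_4\lesssim\varrho^{-1}$.

Moreover $|\int f_0|=|\int f_1|\lesssim\varrho^{-1/2}$ and $\int|y||f_0|\lesssim\varrho^{1/2}$. Expanding the kernels to first order gives, for $|x|>\varrho$,
$$|\mathcal Sf_0(x)|\lesssim\varrho^{-1/2}|x|^{-2},\qquad|\mathcal Kf_0(x)|\lesssim\varrho^{-1/2}|x|^{-1}.$$
This proves the first two bounds. The third follows from the second by Hölder's inequality on dyadic annuli.

(b) Let $\varepsilon=\|f\|_1$ and $1/q=1-\theta/6$, so that $\|f\|_q\le\varepsilon^{1-\theta/3}$. On $\{|x|\le\varrho\}$ use Hölder's inequality and the bounds $\mathcal S:L^q\to L^q$ and $\mathcal K:L^q\to L^{2q/(2-q)}$. Outside this disc use (a) and (2). The left side of (b) is then $\lesssim\varrho^{\theta/3}\varepsilon^{1-\theta/3}+\varrho^{-1/2}$. Take $\varrho=\varepsilon^{-2}$.

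(c) The $\mathcal W$ parts follow from (a). For the increments, use that $\mathcal S$ is bounded on $L^{4/3}$ and that $\|\mathcal Kf'\otimes\mathcal Kg\|_{4/3}\lesssim\|f'\|_{4/3}\|\mathcal Kg\|_2$. ∎

The next lemma provides the Da Prato–Debussche field.

**Lemma 4.** Let $n\ge16$ and let $A\ge A_*(n)$ be large. Let $g=(g_k)$ be progressively measurable vector fields with
$$N:=\sup_{t\le T}\big[\|\langle x\rangle^2g(t)\|_2+\|\langle x\rangle^2\operatorname{div}g(t)\|_2\big]_n<\infty .$$
Then
$$d\zeta=A\Delta\zeta\,dt-\sum_k\operatorname{div}(\sigma_k\zeta+g_k)\,dW^k,\qquad\zeta(0)=0,\tag{3}$$
has a unique mild solution in $L^n(\Omega\times[0,T];H^1)$. It satisfies $\int\zeta(t)\,dx=0$ and $\mathbb E\zeta(t)=0$. With a constant independent of $A$,
$$\Big[\|\zeta\|_{C^{1/8}_tH^{1/8}}+\sup_t\|\langle x\rangle^2\zeta(t)\|_2+\|\zeta\|_*\Big]_n\lesssim AN.\tag{4}$$

*Proof.* Let $\mathbb H$ be the space of progressive elements of $L^n(\Omega\times[0,T];L^2(\ell^2))$. For $H\in\mathbb H$ put
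$$\mathcal IH(t)=\sum_k\int_0^te^{A(t-s)\Delta}H_k\,dW^k.$$

*Existence.* We recall the proof of stochastic maximal regularity. The Burkholder–Davis–Gundy (BDG) inequality gives $\mathbb E\|\nabla\mathcal IH(t)\|_2^n\lesssim\mathbb E\,q(t)^{n/2}$, where
$$q(t)=\int_0^t\!\!\int|z|^2e^{-2A|z|^2(t-s)}|\hat H(s,z)|^2\,dz\,ds.$$
For $\phi\ge0$ we have $\int q\phi\,dt\lesssim A^{-1}\int\|H(s)\|_2^2\,\mathcal M\phi(s)\,ds$, where $\mathcal M$ is the maximal function. By duality and the maximal inequality,
$$\|\sigma\cdot\nabla\mathcal IH\|_{\mathbb H}\lesssim A^{-1/2}\|H\|_{\mathbb H}.$$
For large $A$, the equation $H=\operatorname{div}g-\sigma\cdot\nabla\mathcal IH$ therefore has a unique solution, and $\|H\|_{\mathbb H}\lesssim N$. Then $\zeta=-\mathcal IH$ solves (3) and has zero expectation.

*Hölder bound.* Uniformly in $A\ge1$ and $0<s\le T$,
$$\|e^{As\Delta}\|_{L^2\to H^{1/8}}\lesssim s^{-1/16},\qquad \|(e^{A\delta\Delta}-1)e^{As\Delta}\|_{L^2\to H^{1/8}}\lesssim\delta^{1/4}s^{-5/16}.$$
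Since $s^{-5/8}\in L^{8/7}(0,T)$, BDG and Hölder's inequality give $[\|\zeta(t+\delta)-\zeta(t)\|_{H^{1/8}}]_n\lesssim\delta^{1/4}N$. Kolmogorov's criterion bounds the first term of (4).

*Weighted bound.* Let $\phi_0=1+|x|^2/A$ and $\phi=\phi_0/(1+\varepsilon\phi_0)$, so that $|\nabla\phi|\le A^{-1/2}\phi$. Apply Itô's formula [KR] to $\|\phi\zeta\|_2^2$. For $A\ge4\kappa$, the drift is at most
$$(4\kappa-2A)\|\phi\nabla\zeta\|_2^2+4A^{1/2}\|\phi\nabla\zeta\|_2\|\phi\zeta\|_2+2\|\phi\operatorname{div}g\|_2^2\le4\|\phi\zeta\|_2^2+2\|\phi\operatorname{div}g\|_2^2.$$
We have $\int\phi^2\zeta\,\sigma_k\cdot\nabla\zeta=-\int\zeta^2\phi\,\sigma_k\cdot\nabla\phi$. So the quadratic variation has density $\lesssim\|\phi\zeta\|_2^4+\|\phi\operatorname{div}g\|_2^4$. BDG, Gronwall's lemma and the limit $\varepsilon\to0$ give $[\sup_t\|\phi_0\zeta\|_2]_n\lesssim N$. This bounds the second term of (4).

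The third term is controlled by the first two, because $\|f\|_{4/3}\le\|f\|_1^{1/2}\|f\|_2^{1/2}$. Testing (3) with cutoffs that increase to $1$ gives $\int\zeta=0$. ∎

Equation (3) can be rewritten as
$$\mathcal L\zeta=(A-\kappa)\Delta\zeta\,dt-\sum_k\operatorname{div}g_k\,dW^k.\tag{5}$$
So adding $\zeta$ trades a stochastic error for the stress $(A-\kappa)\mathcal S\zeta$.

## 3. The iteration

Until Section 7 we work with the augmented filtration $(\mathcal F_t)$ of $W$. We may assume $m\ge4$.

A *subsolution* is an adapted pair $(\omega,R)$ with
$$\mathcal L\omega+\mathcal C(u\otimes u)\,dt=\mathcal CR\,dt,\qquad u=\mathcal K\omega,\qquad\omega(0)=\omega_0,\qquad R(0)=0.$$
Here $\omega$ has mean zero and is continuous in $L^2$. The stress $R$ is symmetric, trace-free and right-continuous in $L^{4/3}$. Set
$$\mathcal N(\omega,R)=[\|\omega\|_*]_{4m}+[\|R\|_*]_{2m},\qquad\|f\|_-=\sup_{\|\varphi\|_{C^2}\le1}|\langle f,\varphi\rangle|.$$

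**Proposition 5.** There is a positive integer $P\le C\alpha^{-2}$, with $C$ absolute, such that the following holds for every sufficiently large power of two $\lambda$. For every subsolution with $\mathcal N(\omega,R)\le\lambda^{1/10}$ there is a subsolution $(\omega',R')$ with
$$\mathcal N(\omega',R')\le\lambda^P,\qquad[\sup_t\|R'\|_1]_m\le\lambda^{-1/4},\tag{6}$$
$$[\sup_t\|\omega'-\omega\|_1]_m\lesssim[\sup_t\|R\|_1]_m^{1/2}+\lambda^{-1},\qquad[\sup_t\|\omega'-\omega\|_-]_m\le\lambda^{-1}.\tag{7}$$

*Proof of Theorem 1.* Let $Z\in C_c^\infty$ be a symmetric trace-free matrix field. Put $u_0=\mathcal K\omega_0$ and
$$\bar\omega(t)=\omega_0+t(\kappa\Delta\omega_0-u_0\cdot\nabla\omega_0)+t^2\mathcal CZ.$$
Let $\zeta$ solve (3) with $g_k=\sigma_k\bar\omega$ and $A=A_*(4m)$. Set $\omega^{(0)}=\bar\omega+\zeta$ and
$$R^{(0)}=u^{(0)}\mathring\otimes u^{(0)}-u_0\mathring\otimes u_0+2tZ+\mathcal S\big(\kappa(\omega_0-\bar\omega)+(A-\kappa)\zeta\big).$$
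By (5) and Lemmas 3 and 4, this is a subsolution with $\mathcal N<\infty$.

Choose $\lambda_0$ large and put $\lambda_{n+1}=\lambda_n^{10P}$. Proposition 5, applied with $\lambda=\lambda_n$, produces $(\omega^{(n+1)},R^{(n+1)})$ from $(\omega^{(n)},R^{(n)})$. For $n\ge1$, the increment $\delta_n=\omega^{(n+1)}-\omega^{(n)}$ satisfies
$$[\sup_t\|\delta_n\|_1]_m\lesssim\lambda_{n-1}^{-1/8},\qquad[\|\delta_n\|_*]_m\le2\lambda_{n-1}^{10P^2}.$$
Take $\theta=1/(200P^2)$ and $1/p_0=1-\theta/2$. Interpolation and Lemma 3(b) give
$$\big[\sup_t(\|\delta_n\|_{p_0}+\|\mathcal K\delta_n\|_2)\big]_m\lesssim\lambda_{n-1}^{-(1-\theta)/8+1/20}\le\lambda_{n-1}^{-1/20}.$$
Hence $\omega^{(n)}$ converges in $L^m(\Omega;C_t(L^1\cap L^{p_0}\cap\dot H^{-1}))$ to an adapted process $\omega$. Note that $p_0\ge1+1/(400P^2)\ge1+c\alpha^4$.

The stresses tend to zero in $L^1$. The stochastic integrals converge because $\sum_k\langle f,\sigma_k\cdot\nabla\varphi\rangle^2\lesssim\|f\|_1^2\|\nabla\varphi\|_\infty^2$. So $\omega$ solves (E).

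Finally, (7) and $\mathbb E\zeta=0$ give
$$\|\mathbb E\omega(T)-\bar\omega(T)\|_-\le\sum_n\lambda_n^{-1}\le1.$$
Let $Z$ run through the multiples of a field with $\mathcal CZ\ne0$. This gives infinitely many values of $\mathbb E\omega(T)$, and hence infinitely many laws. ∎

Sections 4–6 prove Proposition 5.

## 4. The perturbation

### 4.1 Parameters

Set
$$J=\lceil70/\alpha\rceil,\quad b=\lambda^J,\quad s_j=b^{-j},\quad h=s_J,\quad\tau=b^{-32},\quad A=\tau^{-1},\quad M=(\lambda b)^2,$$
$$\tau_0=\tau,\qquad\tau_j=\tau b^{-5}M^{1-j}\quad(1\le j\le J),\qquad r=\frac{\tau_J}{\lambda h}.$$
For $j\ge1$ we have $\tau_j=\tau s_j^2\,b^{-3}\lambda^{2-2j}$. Therefore
$$b^{-5}\tau s_j^2\le\tau_j\le\tau s_j^2,\qquad b^{-38}h\le r\le\tau h,\qquad h^\alpha\le b^{-70},\qquad r,\tau_J\ge h^3.\tag{8}$$

A *level-$j$ interval* is an interval $[i\tau_j,(i+1)\tau_j)$. These are nested dyadic intervals. The level-0 intervals $I_i=[t_i,t_{i+1})$, with $t_i=i\tau$, are called *periods*. The level-$J$ intervals are called *trips*.

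We write $Z\prec z$ if, for all $\varepsilon>0$ and $n<\infty$, we have $[Z]_n\le\lambda^\varepsilon z$ once $\lambda$ exceeds a threshold independent of $(\omega,R)$. This relation is stable under sums and products. When it holds uniformly, it is also stable under maxima of polynomially many (in $\lambda$) variables.

A field $f$ is *tame* if $\|f\|_*\prec h^{-C}$ for an absolute constant $C$.

Fix a smooth radial probability density $\rho$ supported in the unit disc, and let $\rho_s=s^{-2}\rho(\cdot/s)$. Divide the disc into $M$ cells of equal $\rho$-mass, using $\lambda b$ equal sectors and $\lambda b$ radial quantiles. Choose a point $y_l$ in each cell. The mean diameter of the cells is $O(1/(\lambda b))$. Comparing both terms below with $\rho_s*\rho_{s/b}$ gives
$$\Big\|\rho_s-\frac1M\sum_{l=1}^M\rho_{s/b}(\cdot-sy_l)\Big\|_1\lesssim\lambda^{-1}.\tag{9}$$

### 4.2 The dipole

Let $k_1$ be the first positive zero of the Bessel function $\mathsf J_1$. The Lamb–Chaplygin stream function is
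$$\psi(x)=\Big(\frac{2\mathsf J_1(k_1|x|)}{k_1\mathsf J_1'(k_1)|x|}-1\Big)x_2\quad(|x|\le1),\qquad\psi(x)=-\frac{x_2}{|x|^2}\quad(|x|\ge1).$$
It is $C^1$, and $\Delta\psi=-k_1^2(\psi+x_2)1_{|x|<1}$ is Lipschitz. In particular $(\nabla^\perp\psi-e_1)\cdot\nabla\Delta\psi=0$.

For a unit vector $\xi$, let $O_\xi$ be the rotation taking $e_1$ to $\xi$. Put
$$\psi_\xi(x)=\psi(O_\xi^{-1}x/r),\qquad\Theta_\xi=\Delta\psi_\xi,\qquad V_\xi=\nabla^\perp\psi_\xi=\mathcal K\Theta_\xi.$$
Then $\Theta_\xi$ is odd and supported in $|x|\le r$. By scaling,
$$\mathcal C(V_\xi\otimes V_\xi)=r^{-1}\xi\cdot\nabla\Theta_\xi,\tag{10}$$
$$\|\Theta_\xi\|_1+r\|\Theta_\xi\|_2+\|V_\xi\|_2+r^{-1/2}\|V_\xi\|_{4/3}\lesssim1.\tag{11}$$

Let $\Gamma_\xi=2\pi r\operatorname{curl}(\xi\rho_h)=-2\pi r\,\xi^\perp\cdot\nabla\rho_h$. Then
$$r^{-1}\xi\cdot\nabla\Gamma_\xi=\mathcal C\big(2\pi\,\xi\mathring\otimes\xi\,\rho_h\big).\tag{12}$$
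By Newton's theorem, $\Theta_\xi-\Gamma_\xi=\Delta\Psi_\xi$, where
$$\Psi_\xi(x)=\psi_\xi(x)+r\,\frac{x\cdot\xi^\perp}{|x|^2}\int_{|y|<|x|}\rho_h(y)\,dy.$$
This function is odd, vanishes for $|x|\ge h$, and is $O(r/|x|)$. Hence
$$\int\Psi_\xi=0,\qquad\|\Psi_\xi\|_1\lesssim rh.\tag{13}$$

### 4.3 The itinerary

On each period $I_i$, everything defined in this subsection is determined by $R(t_i)$. It is therefore $\mathcal F_{t_i}$-measurable.

**Sampling the stress.** Let $\bar R=R(t_i)1_{[-\lambda,\lambda)^2}$. For the four directions $\xi=e_1,\ e_2,\ (e_1+e_2)/\sqrt2,\ (e_1-e_2)/\sqrt2$, set respectively
$$c_\xi=2\bar R_{11}^-,\quad2\bar R_{11}^+,\quad2\bar R_{12}^-,\quad2\bar R_{12}^+.$$
Then $c_\xi\ge0$ and $\sum_\xi c_\xi\,\xi\mathring\otimes\xi=-\bar R$. Let $\mu=\sum_\xi\int c_\xi$.

Suppose $0<\mu\le\lambda^{1/2}$, and put $\eta=\sqrt\mu$. Divide $[-\lambda,\lambda)^2$ into squares $Q$ of side $b^{-2}$, with centres $x_Q$. Form a list of $b^5$ pairs $(x_l,\xi_l)$ by entering each pair $(x_Q,\xi)$, in a fixed order, $\lfloor b^5\mu^{-1}\int_Qc_\xi\rfloor$ times. At most $16\lambda^2b^4$ places remain, and we fill them with $(0,e_1)$.

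If $\mu=0$ or $\mu>\lambda^{1/2}$, put $\eta=0$ and fill the whole list with $(0,e_1)$. In all cases,
$$\eta\le\lambda^{1/4},\qquad\eta^2\lesssim\sup_t\|R\|_1.\tag{14}$$

**The tree.** On the $l$-th level-1 subinterval of $I_i$, set $\xi(t)=\xi_l$ and $Y_1(t)=x_l$. For $1\le j<J$, on the $l$-th level-$(j+1)$ subinterval of a level-$j$ interval, set
$$Y_{j+1}=Y_j+s_jy_l.$$
Write $Y=Y_J$. Then $|Y-Y_j|\le2s_j$ and $|Y|\le2\lambda$.

**The trips.** Fix $\chi\in C_c^\infty(0,1)$ with $2\pi\int\chi^2=1$. On the trip starting at time $t'$, put
$$a(t)=\eta\,\chi\Big(\frac{t-t'}{\tau_J}\Big),\qquad X(t)=Y+\frac\xi r\int_{t'}^ta(s)\,ds.$$
For large $\lambda$,
$$|X-Y|\le C\eta\lambda h\le bh/\lambda.\tag{15}$$

**Averaging.** Let $\Pi_j$ denote time averaging over level-$j$ intervals. Define
$$f_J=2\pi a^2\,\xi\mathring\otimes\xi\,\rho_h(\cdot-X),\qquad f_j=\eta^2\,\xi\mathring\otimes\xi\,\rho_{s_j}(\cdot-Y_j)\quad(1\le j<J),\qquad f_0=\Pi_0f_1.$$
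For $0\le j<J$, put
$$Q_j=\Pi_jf_{j+1}-f_j,\qquad\Phi_j(t)=\int_0^t(f_{j+1}-\Pi_jf_{j+1})\,ds.$$
Then
$$f_J=f_0+\sum_{j<J}(Q_j+\partial_t\Phi_j).\tag{16}$$

**Lemma 6.** For all $t\le T$,
$$\|R(t)+f_0(t)\|_1+\sum_{j<J}\|Q_j(t)\|_1\lesssim\lambda^{-1/2}(1+\|R\|_*)^2.$$

*Proof.* We have $Q_0=0$. For $1\le j\le J-2$, (9) gives $\|Q_j\|_1\lesssim\eta^2/\lambda$.

Within a level-$(J-1)$ interval, the average of $f_J$ over a trip is $\eta^2\,\xi\mathring\otimes\xi\,(\nu*\rho_h)(\cdot-Y)$. Here $\nu$ is a probability measure, the same for all these trips. By (15), it is supported in $|x|\le s_{J-1}/\lambda$. Hence (9) gives
$$\|Q_{J-1}\|_1\lesssim\eta^2/\lambda+\|\nu*f_{J-1}-f_{J-1}\|_1\lesssim\eta^2/\lambda\le\lambda^{-1/2}.$$

Now let $t\in I_i$. If $\mu>\lambda^{1/2}$, then $f_0=0$ and $\|R\|_*\gtrsim\lambda^{1/2}$. So $\|R(t)\|_1\lesssim\lambda^{-1/2}\|R\|_*^2$.

If $\mu\le\lambda^{1/2}$, the errors from rounding and from moving mass to the centres $x_Q$ give
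$$\|f_0+\rho_{1/b}*\bar R\|_1\lesssim\mu\lambda^2/b\le\lambda^{-1}.$$
By (2), $\|R(t_i)-\bar R\|_1\lesssim\lambda^{-1/2}\|R\|_*$. The times $t$ and $t_i$ lie in the same dyadic interval of length $1/b$, so
$$\|R(t)-\rho_{1/b}*R(t_i)\|_{4/3}\le2b^{-1/16}\|R\|_*\le2\lambda^{-4}\|R\|_*.$$
Use Hölder's inequality on $|x|\le\lambda$ and (2) outside. The $L^1$ norm of this last difference is then $\lesssim\lambda^{-1/2}\|R\|_*$. ∎

The function $\Phi_j$ vanishes at the endpoints of level-$j$ intervals. Therefore
$$\|\mathcal C\Phi_j(t)\|_\infty\lesssim\eta^2\tau_js_{j+1}^{-4}\le\eta^2\tau b^4s_j^{-2}.$$
It is supported in $|x-Y(t)|\le4s_j$ if $j\ge1$, and in $|x-Y(t)|\le4\lambda$ if $j=0$. Since $\eta^2\lambda^2\le b$, the *temporal corrector* $\omega^{\rm t}=-\sum_{j<J}\mathcal C\Phi_j$ satisfies
$$\|\omega^{\rm t}(t)\|_1+\big\|(h+|x-Y(t)|)\,\omega^{\rm t}(t)\big\|_2\lesssim\tau b^5=b^{-27}.\tag{17}$$

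### 4.4 The new subsolution

On the trip starting at $t'$, let
$$B(t)=\sum_k\sigma_k(Y)(W^k_t-W^k_{t'}).$$
By (H), this is a Brownian motion with covariance $2\kappa I$ per unit time. There are polynomially many trips, so
$$\sup_t|B(t)|\prec\sqrt{\tau_J}\le\sqrt\tau\,h,\qquad\max_{\rm trips}\|B\|_{C^{1/4}}\prec1.\tag{18}$$
Define
$$\omega^{\rm p}=a\,\Theta_\xi(\cdot-X-B),\qquad\omega^{\rm c}=-a\,\Gamma_\xi(\cdot-X-B),\qquad w=\mathcal K\omega^{\rm p},\qquad\tilde f=f_J(\cdot-B).$$
These fields vanish near the endpoints of each trip.

Apply Itô's formula to $\omega^{\rm p}+\omega^{\rm c}=a\,\Delta\Psi_\xi(\cdot-X-B)$, tested against a smooth function. The second-order term produced by $B$ cancels the term $-\kappa\Delta$ in $\mathcal L$. Using (10) and (12), we obtain
$$\begin{aligned}\mathcal L(\omega^{\rm p}+\omega^{\rm c})+\mathcal C(w\otimes w)\,dt={}&\big(\dot a\,\Delta\Psi_\xi(\cdot-X-B)+\mathcal C\tilde f\big)\,dt\\&+\sum_k\operatorname{div}\big((\sigma_k-\sigma_k(Y))(\omega^{\rm p}+\omega^{\rm c})\big)\,dW^k.\end{aligned}\tag{19}$$

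Let $\zeta$ solve (3) with $A=\tau^{-1}$ and
$$g_k=(\sigma_k-\sigma_k(Y))(\omega^{\rm p}+\omega^{\rm c})+\sigma_k\omega^{\rm t}.$$
Set
$$\varpi=\omega^{\rm c}+\omega^{\rm t}+\zeta,\qquad\omega'=\omega+\omega^{\rm p}+\varpi,\qquad u'=\mathcal K\omega'.$$
By (5), (16) and (19), all stochastic errors cancel, and $\mathcal L\omega'+\mathcal C(u'\otimes u')\,dt=\mathcal CR'\,dt$ with
$$R'=R+f_0+\sum_{j<J}Q_j+(\tilde f-f_J)+\mathcal SE+\big(u'\mathring\otimes u'-u\mathring\otimes u-w\mathring\otimes w\big),\tag{20}$$
$$E=\dot a\,\Psi_\xi(\cdot-X-B)-\kappa\omega^{\rm t}+(A-\kappa)\zeta.$$
The fields $\omega^{\rm p}$, $\varpi$ and $E$ have mean zero. Since $R(0)=0$, we have $\eta=0$ on $I_0$. So $(\omega',R')=(\omega,R)$ on $I_0$, and the initial conditions are preserved.

**Tameness.** On each trip, each of
$$\omega^{\rm p},\quad\omega^{\rm c},\quad\omega^{\rm t},\quad f_j,\quad Q_j,\quad\tilde f,\quad\dot a\,\Psi_\xi(\cdot-X-B)$$
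has the form $G(t,x)$ or $G(t,x-B(t))$, with $G$ supported in $|x|\le3\lambda$. The size of $G$ and its Lipschitz constant in $(t,x)$ are bounded by fixed powers of $\eta$, $1/r$, $1/h$ and $1/\tau_J$. Each of these four numbers is at most $h^{-3}$.

Jumps between trips affect $\|\cdot\|_*$ only for $\delta>\tau_J$, and cost at most a factor $\tau_J^{-1/16}$. By (18), all these fields are tame.

Since $\operatorname{div}\sigma_k=0$, the same bounds give
$$\sup_t\big(\|\langle x\rangle^2g\|_2+\|\langle x\rangle^2\operatorname{div}g\|_2\big)\prec h^{-C}.$$
By Lemma 4, $\zeta$ is tame and
$$\|\zeta\|_{C_t^{1/8}H^{1/8}}+\sup_t\|\langle x\rangle^2\zeta\|_2\prec h^{-C}.\tag{21}$$

## 5. Concentration of the Da Prato–Debussche field

The next lemma is the main estimate. It beats the artificial viscosity $A=b^{32}$.

**Lemma 7.** $\sup_t\|\zeta(t)\|_1\prec b^{-35}$.

*Proof.* **Step 1: a weight.** Define the parabolic distance to the itinerary,
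$$D_i(t,x)=h+\inf_{0\le s<t_{i+1}}\Big(|x-Y(s)|+\sqrt{A|t-s|}\Big),$$
and let $D(t,x)=D_i(t,x)$ for $t\in I_i$. The function $D_i$ is $\mathcal F_{t_i}$-measurable, and $D_i\le D_{i-1}$. Also
$$|x|-2\lambda\le D(t,x)\le h+|x-Y(t)|\le|x|+3\lambda.\tag{22}$$

Suppose $D(t,x)\le s_j$ with $1\le j<J$. Then $|x-Y(s)|\le s_j$ for some $s$ with $|t-s|\le\tau s_j^2$. By (8), these times $s$ meet $O(b^5)$ level-$j$ intervals. On each of them, $Y$ stays within $2s_j$ of a fixed point. Hence
$$|\{x:D(t,x)\le s_j\}|\lesssim b^5s_j^2.$$
Sum over the sets $\{s_{j+1}\le D\le s_j\}$, and use (22) where $D>s_1$. For $\varrho\ge 2$ this gives
$$\int_{|x|\le\varrho}D(t,x)^{-2}\,dx\lesssim b^7+\lambda^2b^2+\log\varrho.$$
Take $\varrho=h^{-L}$, where $L$ is a large fixed integer. By Cauchy–Schwarz,
$$\|f\|_1\lesssim b^{7/2}\|D(t)f\|_2+h^L\|\langle x\rangle^2f\|_2.\tag{23}$$

**Step 2: the source.** By (15), $\omega^{\rm p}+\omega^{\rm c}$ is supported in $|x-Y|\le bh+|B|$. Its $L^2$ norm is $\lesssim\eta/r$. By (H), (8), (18) and (22),
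$$\sup_t\big\|D\,(\sigma-\sigma(Y))(\omega^{\rm p}+\omega^{\rm c})\big\|_2\prec(bh)^{1+\alpha}\,\frac br\le b^{41}h^\alpha\le b^{-29}.$$
Together with (17), this gives
$$\sup_t\|D(t)g(t)\|_2\prec b^{-27}.\tag{24}$$

**Step 3: a closed weighted estimate.** Fix a moment $n\ge16$ and put
$$\mathcal X=\sup_t\big[\|D(t)\zeta(t)\|_2\big]_n,\qquad\mathcal G=\sup_t\big[\|D(t)g(t)\|_2\big]_n.$$
By (21) and (22), $\mathcal X<\infty$. Let $F_k=\sigma_k\zeta+g_k$. For $L$ large, (21) and (23) give
$$\big[\|D(s)F(s)\|_2+\lambda\|F(s)\|_1\big]_n\lesssim\lambda b^{7/2}(\mathcal X+\mathcal G)+h.\tag{25}$$

Let $\delta=h^L$ and extend $\zeta$ by zero to negative times. Then
$$\zeta(t)=\big(\zeta(t)-e^{A\delta\Delta}\zeta(t-\delta)\big)-\sum_k\int_0^{(t-\delta)^+}\operatorname{div}e^{A(t-s)\Delta}F_k(s)\,dW^k_s.\tag{26}$$
Call the first bracket $e$. By (21), $\|e\|_2\prec(A\delta)^{1/16}h^{-C}$ and $\|\langle x\rangle^2e\|_2\prec h^{-C}$. So for $L$ large,
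$$\|D(t)e\|_2\lesssim\lambda\|e\|_2^{1/2}\|\langle x\rangle^2e\|_2^{1/2}\prec h^2.$$

The weight $D(t)$ cannot be moved inside the whole stochastic integral, because it is not known at early times. For $t\in I_i$, split the integral into the ranges $s\in I_i$, $s\in I_{i-1}$ and $s<t_{i-1}$. For these three pieces, bound $D(t,x)$ from above by
$$\tilde D(x)=D_i(t,x),\qquad\tilde D(x)=D_{i-1}(t,x),\qquad\tilde D(x)=|x|+3\lambda,$$
respectively. Each $\tilde D$ is known at the start of its range, so it can be moved inside that piece of the integral.

For $s$ in the corresponding range and all $x,y$,
$$\tilde D(x)\le D(s,y)+|x-y|+5\lambda\sqrt{A(t-s)}.$$
In the first two cases this is the triangle inequality. In the third it follows from (22) and $A(t-s)\ge1$.

The planar heat kernel $p_v$ satisfies
$$\|\nabla p_v\|_1+\big\|(|x|+\sqrt v)\nabla p_v\big\|_2\lesssim v^{-1/2}.$$
By Young's inequality,
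$$\big\|\tilde D\operatorname{div}e^{A(t-s)\Delta}F(s)\big\|_2\lesssim\big(A(t-s)\big)^{-1/2}\big(\|D(s)F(s)\|_2+\lambda\|F(s)\|_1\big).$$
Apply BDG in $L^2$ to the three pieces, followed by Minkowski's inequality and (25). This yields
$$\mathcal X\lesssim\big(A^{-1}\log(T/\delta)\big)^{1/2}\big(\lambda b^{7/2}(\mathcal X+\mathcal G)+h\big)+h.$$
Since $A^{-1/2}=b^{-16}$, for large $\lambda$ we get $\mathcal X\le b^{-12}(\mathcal X+\mathcal G)+Ch$. By (24), $\|D(t)\zeta(t)\|_2\prec b^{-39}$. Then (23) gives $\|\zeta(t)\|_1\prec b^{-35}$, uniformly in $t$.

**Step 4: the supremum in time.** The last bound also holds for the maximum over the grid $\delta\mathbb N_0\cap[0,T]$. Between grid points, use (21) and the inequality $\|f\|_1\lesssim\|f\|_2^{1/2}\|\langle x\rangle^2f\|_2^{1/2}$. The $L^1$ oscillation of $\zeta$ is $\prec\delta^{1/16}h^{-C}\le h$ for $L$ large. ∎

## 6. Proof of Proposition 5

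**The increment.** We have $\|\omega^{\rm c}\|_1\lesssim\eta r/h\le\eta\tau$. With (17) and Lemma 7, this gives
$$\sup_t\|\varpi\|_1\prec b^{-27}.\tag{27}$$
By (11), $\|\omega^{\rm p}\|_1\lesssim\eta$. Since $\omega^{\rm p}$ has mean zero and is supported in a disc of radius $r$, we also have $\|\omega^{\rm p}\|_-\lesssim\eta r$. Together with (14), these bounds prove (7).

**The stress.** Lemma 6 controls the first three terms of (20). By (18),
$$\sup_t\|\tilde f-f_J\|_1\lesssim\lambda^{1/2}\sup_t|B|/h\prec\lambda^{-1}.$$
By (13) and the choice of $r$,
$$\|\dot a\,\Psi_\xi\|_1\lesssim\eta\,rh/\tau_J=\eta/\lambda\le\lambda^{-3/4}.$$
Lemma 7 gives $A\sup_t\|\zeta\|_1\prec b^{-3}$. With (17), we get $\sup_t\|E\|_1\prec\lambda^{-3/4}$.

The fields $E$ and $\varpi$ are tame and have mean zero. Put $v=\mathcal K\varpi$. Lemma 3(b), with $\theta$ arbitrarily small, gives
$$\sup_t\|\mathcal SE\|_1\prec\lambda^{-3/4},\qquad\sup_t\|v\|_2\prec b^{-27}.$$
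Since $u'=u+w+v$, the last bracket in (20) has $L^1$ norm
$$\lesssim\|u\|_4\|w\|_{4/3}+(\|u\|_2+\|w\|_2+\|v\|_2)\|v\|_2.$$
Here $\|u\|_2+\|u\|_4\lesssim\|\omega\|_*$ by Lemma 3(a). By (11), $\|w\|_2\lesssim\eta$ and $\|w\|_{4/3}\lesssim\eta r^{1/2}$. Altogether,
$$\sup_t\|R'\|_1\lesssim\lambda^{-1/2}(1+\|R\|_*)^2+(1+\|\omega\|_*)Z_1,\qquad Z_1\prec\lambda^{-3/4}.$$
Since $\mathcal N(\omega,R)\le\lambda^{1/10}$, for large $\lambda$ we obtain
$$[\sup_t\|R'\|_1]_m\le C\lambda^{-3/10}\le\lambda^{-1/4}.$$

**The bound on $\mathcal N$.** Tameness and Lemma 3(c) give
$$\|\omega'\|_*\le\|\omega\|_*+Z_2,\qquad\|R'\|_*\le\|R\|_*+(1+\|\omega\|_*)Z_2,$$
where $Z_2\prec h^{-C_0}$ for an absolute integer $C_0$. Now apply Hölder's inequality, recalling that $\|\omega\|_*$ is controlled in $L^{4m}(\Omega)$. We get $\mathcal N(\omega',R')\le h^{-C_0-1}=\lambda^P$ with $P=(C_0+1)J^2$.

This proves (6), and completes the proofs of Proposition 5 and Theorem 1. ∎

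## 7. Proof of Theorem 2

We stop a solution from Theorem 1 when it becomes large, and continue it by the usual compactness argument.

Let $\omega$ be such a solution, and let $K>\|\omega_0\|_1+\|\omega_0\|_p$. Let $\mathfrak t$ be the first time at which $\|\omega\|_1+\|\omega\|_p=K$, with $\mathfrak t=\infty$ if there is none. The set
$$\mathcal B=\{f:\|f\|_1+\|f\|_p\le K\}$$
is compact and metrisable in the weak topology of $L^p$.

**Approximation.** Let $\mathsf k_\varepsilon(x)=\chi_\varepsilon(|x|)\,x^\perp/(2\pi|x|^2)$, where $\chi_\varepsilon\in C_c^\infty((0,\infty);[0,1])$ equals $1$ on $[\varepsilon,1/\varepsilon]$. Set $\omega^\varepsilon=\omega$ before time $\mathfrak t$. From time $\mathfrak t$ on, solve
$$\mathcal L\omega^\varepsilon+\operatorname{div}\big((\mathsf k_\varepsilon*\omega^\varepsilon)\,\omega^\varepsilon\big)\,dt=\varepsilon\Delta\omega^\varepsilon\,dt,\qquad\omega^\varepsilon(\mathfrak t)=\rho_\varepsilon*\omega(\mathfrak t).$$
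The linear part is coercive, and the nonlinearity is locally Lipschitz from $L^2$ to $H^{-1}$. So the variational theory [KR] applies after truncating the drift velocity.

All transport fields are divergence-free. Itô's formula for convex functions of $\omega^\varepsilon$ therefore shows that its $L^q$ norms, $1\le q\le2$, do not increase. Hence the truncation can be removed, and $\omega^\varepsilon$ stays in $\mathcal B$.

**The limit.** For $\varphi\in C_c^\infty$, the Delort–Schochet symmetrisation [S] writes the nonlinear drift as
$$\frac12\iint\mathsf k_\varepsilon(x-y)\cdot\big(\nabla\varphi(x)-\nabla\varphi(y)\big)f(x)f(y)\,dx\,dy,\qquad f=\omega^\varepsilon.$$
The kernel is $O(\min(1,|x-y|^{-1}))$. So this expression converges, uniformly on $\mathcal B$, to $-\langle\mathcal C(\mathcal Kf\otimes\mathcal Kf),\varphi\rangle$. The limit is continuous on $\mathcal B$, because $\mathcal K:L^p\to L^2_{\rm loc}$ is compact.

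The map $f\mapsto(\langle f,\sigma_k\cdot\nabla\varphi\rangle)_k\in\ell^2$ is also continuous on $\mathcal B$. Indeed, $\sum_k|\sigma_k|^2$ converges locally uniformly by Dini's theorem.

Apart from one jump of size $O(\varepsilon)$, the process $\langle\omega^\varepsilon,\varphi\rangle$ is an Itô process with uniformly bounded coefficients. Hence the laws of $(\omega^\varepsilon,W)$ are tight, and every limit $(\tilde\omega,\tilde W)$ has continuous paths, with $\tilde\omega$ taking values in $\mathcal B$. The martingale identities, including the brackets with $W^k$, pass to the limit by the continuity just shown. So $\tilde\omega$ satisfies (E).

**Finite energy.** Put $\tilde u=\mathcal K\tilde\omega$. Young's inequality gives $\|(1-e^\Delta)\tilde u\|_2\lesssim K$. Since $p\le4/3$, the product $\tilde u\otimes\tilde u$ is bounded in $L^q$ with $q=p/(2-p)\in(1,2]$. Thus the equation for $e^\Delta\tilde u$ has drift bounded in $L^2$ and diffusion coefficient bounded in $L^2(\ell^2)$. BDG gives $\mathbb E\sup_t\|\tilde u\|_2^2<\infty$.

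**Different laws.** The law of each $\omega^\varepsilon$ dominates the measure $\mathbb P(\omega\in\cdot\,,\ \mathfrak t=\infty)$, and so does the law of $\tilde\omega$. The laws of $\omega$ and $\tilde\omega$ therefore differ in total variation by at most $\mathbb P(\mathfrak t<\infty)$. This tends to $0$ as $K\to\infty$.

Consequently, any finite family of solutions from Theorem 1 with different laws yields, for large $K$, equally many bounded solutions with different laws. Hence there are infinitely many such laws. ∎
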